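# Classification of Hecke Symmetries of Type $gl(N)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, for every $N$, the Hecke R-matrices on an $N$-dimensional space whose exterior algebra has the classical dimensions, when the Hecke parameter $a$ is not a root of unity. Each is an exact deformation of multiparameter quantum $gl(N)$, and is conjugate to the Gerstenhaber–Giaquinto–Schack matrix of a Belavin–Drinfeld triple. No classical limit, symmetry or $*$-structure is assumed. For each $N$ the same conclusion holds at all but finitely many roots of unity. We also find all formal deformations of multiparameter quantum $gl(N)$, with their obstructions, whenever $a^2\ne1$ and $a^3\neq1$.

## 1. Introduction

Belavin and Drinfeld [1] showed that the non-skew classical r-matrices of a simple Lie algebra are described by a combinatorial triple and a Cartan parameter. Frønsdal and Galindo [2] approached the quantum problem by deforming the multiparameter R-matrix of $gl(N)$. Their main theorem determines the first order deformations. It leaves open the formal and exact deformations, and does not address R-matrices that are not given as deformations.

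The existence problem has since been solved. Gerstenhaber, Giaquinto and Schack [3] had proposed an R-matrix for every triple. Quantizing twists were constructed by Frønsdal [4] and by Etingof, Schedler and Schiffmann [5], and Schedler [6] proved the conjecture of [3].

The converse question is whether there are any other R-matrices at a numerical value of the Hecke parameter. To our knowledge it has been studied successfully in two situations only. One is $N\le3$, by Ewen and Ogievetsky [7] and Ohn [8]; see also [9]. The other is that of compact quantum groups of non-Kac type, by Neshveyev and Yamashita [10], where no nontrivial triple occurs.

This paper proves the converse for all $N$. **If the Hecke parameter is not a root of unity, every Hecke symmetry of type $gl(N)$ is conjugate to one of the matrices of [3].** The precise statement, which also determines the conjugacy classes, is Theorem 5. Its proof does not use the calculations of [2]. Theorem 6 uses them to determine all formal deformations. The global classification at finitely many roots of unity for each $N$ remains open here, as do the formal deformations when $a^2=1$ or $a^3=1$.

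Several tools come from earlier work. The operator $D$ of Section 4 organizes the classifications in [7, 8], and its interplay with classical dimensions is central to [10]. The algebras of Section 5 are the shape algebras that Ohn used for $N=3$. Theorem 3 plays the part of the fixed point argument in [1].

## 2. Hecke Symmetries and Belavin–Drinfeld Triples

Let $V=\mathbb C^N$, $N\ge2$, with basis $e_i$ and matrix units $E_{ij}$. Fix $a\neq0,\pm1$, and write $a=q^{-2}$, $q=e^\hbar$.

**Definition.** A *Hecke symmetry* is an operator $P$ on $V\otimes V$ such that
$$(P-1)(P+a)=0,\qquad P_{12}P_{23}P_{12}=P_{23}P_{12}P_{23}.\tag{2.1}$$
It is *of type $gl(N)$* if the algebra $T(V)/(\operatorname{Im}(P+a))$ has dimension $\binom Nk$ in each degree $k$. *Conjugation* means conjugation by $g\otimes g$ with $g\in GL(V)$.

Let $\varepsilon_i$ be the orthonormal basis of $\mathbb Z^N$. Put $|\lambda|=\sum\lambda_i$ and $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, and write $E_{\varepsilon_i-\varepsilon_j}=E_{ij}$. The operator $E_{ki}\otimes E_{lj}$ has *weight* $\varepsilon_k+\varepsilon_l-\varepsilon_i-\varepsilon_j$ and *height* $i+j-k-l$. The weights of an operator are those of its nonzero components.

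A *parameter* is a bicharacter $p$ of $\mathbb Z^N$ whose values $p_{ij}=p(\varepsilon_i,\varepsilon_j)$ satisfy $p_{ii}=1$ and $p_{ij}p_{ji}=a$ for $i\ne j$. Equivalently,
$$p(\lambda,\lambda)=a^{(|\lambda|^2-(\lambda,\lambda))/2},\qquad p(\lambda,\mu)p(\mu,\lambda)=a^{|\lambda||\mu|-(\lambda,\mu)}.\tag{2.2}$$
Multiparameter quantum $gl(N)$ is given by the *standard* symmetry
$$P_p(e_i\otimes e_j)=p_{ij}\,e_j\otimes e_i+(1-a)[i<j]\,e_i\otimes e_j,\tag{2.3}$$
where $[i<j]$ is $1$ if $i<j$ and $0$ otherwise. It is of type $gl(N)$.

**Definition.** A *triple* is a bijection $\tau:\Gamma\to\Gamma'$ between two sets of simple roots that preserves scalar products and has no cycles.

Put $\mu_\alpha=\tau\alpha-\alpha$ for $\alpha\in\Gamma$. These vectors are linearly independent, since $\tau$ has no cycles. Let $M_\tau$ be the set of their nonzero combinations with nonnegative integer coefficients. Extend $\tau$ additively, and for positive roots write $\alpha\prec\beta$ if $\beta=\tau^k\alpha$ with $k\ge1$. In that case $\beta-\alpha\in M_\tau$.

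By [1] there are complex alternating forms $s$ on $\mathbb Z^N$ such that
$$s(\alpha-\tau\alpha,\lambda)=\tfrac12(\alpha+\tau\alpha,\lambda),\qquad\alpha\in\Gamma,\ \lambda\in\mathbb Z^N.\tag{2.4}$$
Set $p_s(\lambda,\mu)=q^{2s(\lambda,\mu)+(\lambda,\mu)-|\lambda||\mu|}$. Let $q^s$ act on $e_i\otimes e_j$ by $q^{s(\varepsilon_i,\varepsilon_j)}$, and let $\Pi$ be the flip.

**Theorem 1** (Schedler [6]). *There are explicit signs $\eta_{\alpha\beta}$ and numbers $n_{\alpha\beta}\in\frac12\mathbb Z$, depending only on $\tau$, such that for every solution $s$ of (2.4) the operator*
$$P_{s,\tau}=P_{p_s}+(1-a)\,\Pi\,q^s\sum_{\alpha\prec\beta}\eta_{\alpha\beta}\bigl(q^{-n_{\alpha\beta}}E_{-\alpha}\otimes E_\beta-q^{n_{\alpha\beta}}E_\beta\otimes E_{-\alpha}\bigr)q^s\tag{2.5}$$
*is a Hecke symmetry.*

We shall not need the values of these constants. For $y\in\mathbb C^\Gamma$, define $P_{s,\tau}(y)$ by multiplying the component of weight $\sum m_\alpha\mu_\alpha$ by $\prod y_\alpha^{m_\alpha}$. If no $y_\alpha$ vanishes, this is conjugation by a diagonal matrix. By continuity, $P_{s,\tau}(y)$ is a Hecke symmetry for all $y$.

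Section 3 characterizes these matrices among the deformations of $P_p$. Sections 4–6 show that every Hecke symmetry of type $gl(N)$ is a deformation of some $P_p$. The conclusions are drawn in Sections 7 and 8.

## 3. Deformations of Height Zero

In this section $a^2\ne1$ and $a^3\ne1$. Given a parameter $p$ and simple roots $\alpha,\beta$, write $\alpha\to\beta$ if
$$p(\beta,\lambda)\,p(\lambda,\alpha)=1\quad\text{for all }\lambda\in\mathbb Z^N.\tag{3.1}$$

**Lemma 1.** *The arrows form a triple $\tau_p$. For every restriction $\tau$ of $\tau_p$ there is a solution $s$ of (2.4) with $p_s=p$.*

**Proof.** If $\alpha\to\beta$ and $\alpha'\to\beta'$, then
$$p(\beta,\beta')=p(\beta',\alpha)^{-1}=p(\alpha,\alpha').$$
By (2.2), $a^{(\beta,\beta')}=a^{(\alpha,\alpha')}$. Both exponents lie in $\{2,0,-1\}$, so they are equal. The arrows therefore form an isometric bijection.

If $\gamma$ were the sum of the roots in a cycle, (3.1) and (2.2) would give $a^{(\gamma,\lambda)}=1$ for all $\lambda$. This is impossible, since $(\gamma,\varepsilon_i)=1$ for some $i$.

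Take any solution $s_0$ of (2.4). Then $p_{s_0}$ satisfies (3.1) for the arrows of $\tau$. Hence $p/p_{s_0}$ is an alternating bicharacter of $\mathbb Z^N/\sum_{\alpha\in\Gamma}\mathbb Z\mu_\alpha$. This group is free, because the simple roots are part of a basis and the quotient only identifies basis vectors. So $p/p_{s_0}=q^{2s'}$ for an alternating form $s'$ on it, and we take $s=s_0+s'$. ∎

The linearization of (2.1) at $P=P_p$ is
$$\delta P+P\delta=(1-a)\delta,\tag{3.2}$$
$$\delta_{12}P_{23}P_{12}+P_{12}\delta_{23}P_{12}+P_{12}P_{23}\delta_{12}=\delta_{23}P_{12}P_{23}+P_{23}\delta_{12}P_{23}+P_{23}P_{12}\delta_{23}.\tag{3.3}$$
The next lemma is the part of the result of [2] that we need. We give a proof.

**Lemma 2.** *Let $\delta\ne0$ be a solution of (3.2–3) of weight $\mu\ne0$ and height zero. Then $\mu=\mu_\alpha$ for an arrow of $\tau_p$. Moreover, a certain matrix entry $c_\alpha(\delta)$, whose position depends only on $\mu$, is nonzero.*

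**Proof.** Write $\mu=\varepsilon_k+\varepsilon_l-\varepsilon_i-\varepsilon_j$ with $i\le j$, $k\le l$ and $i+j=k+l$. Transposition replaces $\mu$ by $-\mu$, exchanges the arguments of $p$, and reverses the arrows. So we may assume $i<k\le l<j$.

We write words for tensor monomials, and put $u=\delta(ji)$. Equation (3.2) gives $p_{ji}\delta(ij)=(1-a-P)u$, so $u\ne0$.

Apply (3.3) to $jim$ with $i<m<j$. The result is
$$P_{12}P_{23}(u\otimes m)=p_{im}p_{jm}\,m\otimes u+(1-a)P_{23}(u\otimes m).$$
Since $P-(1-a)=aP^{-1}$, this says
$$a\,P_{23}(u\otimes m)=p_{im}p_{jm}\,P_{12}(m\otimes u).\tag{3.4}$$
If $i<m<k$, the words beginning with $m$ give $u=0$. Hence $k=i+1$ and $l=j-1$.

If $k<l$, take $m=k$. The word $klk$ shows that $u$ has no term $lk$. In all cases, therefore, $u$ is a nonzero multiple of $kl$. Its coefficient is the required entry.

We now compare the following coefficients in (3.3).

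| Range | Input | Output | Equation |
|---|---|---|---|
| $m<i$ | $jim$ | $mkl$ | $p_{km}p_{lm}=p_{im}p_{jm}$ |
| $m=i$ | $jii$ | $kil$ | $p_{ji}p_{ik}=p_{li}$ |
| $m=j$ | $jji$ | $kjl$ | $p_{jk}=p_{ji}p_{lj}$ |
| $m>j$ | $mji$ | $klm$ | $p_{mi}p_{mj}=p_{mk}p_{ml}$ |

For $k\le m\le l$, equation (3.4) gives $a\,p_{lm}=p_{im}p_{jm}p_{mk}$. Together these equations say that $p(\mu,\varepsilon_m)=a^{(\alpha_i,\varepsilon_m)}$ for all $m$. Since $\mu=\alpha_l-\alpha_i$, this means $\alpha_i\to\alpha_l$, by (2.2). ∎

**Theorem 2.** *Let $P$ be a Hecke symmetry whose component of weight zero is $P_p$. Suppose there is $h\in\mathbb Z^N$ such that all other weights $\mu$ of $P$ have height zero and satisfy $(h,\mu)>0$. Then there is a restriction $\tau$ of $\tau_p$ such that, for any $s$ as in Lemma 1, $P=P_{s,\tau}(y)$ for some $y$ with all $y_\alpha\ne0$.*

**Proof.** Restrict $\tau_p$ to $\Gamma=\{\alpha:c_\alpha(P)\ne0\}$. Then $h$ is positive on $M_\tau$.

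For $\alpha\in\Gamma$, the component of $P_{s,\tau}$ of weight $\mu_\alpha$ is nonzero by (2.5). It solves (3.2–3), because $\mu_\alpha$ is not a sum of two elements of $M_\tau$. By Lemma 2, $c_\alpha(P_{s,\tau})\ne0$. We can thus choose $y$ so that $P'=P_{s,\tau}(y)$ has $c_\alpha(P')=c_\alpha(P)$ for $\alpha\in\Gamma$. For the other arrows of $\tau_p$ both entries vanish, by linear independence of the $\mu_\alpha$.

Suppose $P\ne P'$, and choose a weight $\mu$ of $P-P'$ with $(h,\mu)$ minimal. Subtract the relations (2.1) for $P'$ from those for $P$, and take the part of weight $\mu$. By minimality, the result says that the component $(P-P')_\mu$ solves (3.2–3). All its entries $c_\alpha$ vanish, contrary to Lemma 2. ∎

In particular, the conjugacy class of $P_{s,\tau}$ depends only on $p=p_s$ and $\tau$. We denote it by $P(p,\tau)$.

## 4. The Grading

In Sections 4–6, $a$ is not a root of unity and $P$ is of type $gl(N)$.

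Consider the semisimple category of finite-dimensional $U_q(gl_N)$-modules with weights in $\mathbb Z^N$. Let $L_\lambda$ be its simple objects, and $L$ the vector module. Multiply the usual braiding on $L_\lambda\otimes L_\mu$ by $q^{-|\lambda||\mu|}$. The resulting braiding $\sigma$ has eigenvalues $1,-a$ on $L\otimes L$. On $L_{2\lambda}\subset L_\lambda\otimes L_\lambda$ it acts by $a^{(|\lambda|^2-(\lambda,\lambda))/2}$.

By Schur–Weyl duality [11], $\operatorname{End}(L^{\otimes n})$ is the Hecke algebra modulo the ideal generated by the antisymmetrizer on $N+1$ letters. Hence $P$ defines a linear monoidal functor $F$ from polynomial modules to vector spaces, with $F(L)=V$ and $F(\sigma_{L,L})=P$. The determinant is sent to a line, so $F$ extends to the whole category by inverting the determinant; compare [12]. We identify $F(X\otimes Y)$ with $F(X)\otimes F(Y)$.

A monoidal functor preserves duals. The pivotal structure therefore gives a monoidal automorphism $D$ of $F$ such that $F$ takes the right partial quantum trace of a morphism $f$ to $\operatorname{Tr}_2((1\otimes D)F(f))$. The operator $D$ on $V$ is canonically attached to $P$, and $D\otimes D$ commutes with $P$. The quantum dimensions of the exterior powers, and Schur's lemma for $L$, give
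$$\sum_kt^k\operatorname{Tr}D|_{F(\Lambda^kL)}=\prod_{i=1}^N(1+tq^{N+1-2i}),\tag{4.1}$$
$$\operatorname{Tr}_2((1\otimes D)P)\in\mathbb C\cdot1.\tag{4.2}$$

A grading of $V$ preserved by $P$ induces gradings on all $F(X)$ with $X$ polynomial, compatible with morphisms and tensor products. We call a $\mathbb Z$-grading of $V$ *regular* if its nonzero components are lines.

**Lemma 3.** *(a) If $P$ preserves a $\mathbb Z$-grading with degrees $n_1,\dots,n_N$, the graded dimension of $F(L_\lambda)$ is the Schur polynomial $s_\lambda(z^{n_1},\dots,z^{n_N})$.*

*(b) $P$ preserves a regular grading whose components are spanned by eigenvectors of $D$.*

**Proof.** Suppose $P$ preserves a grading by $G_0\times\mathbb Z^r$, with $G_0$ finite abelian. Let $\psi$ be a character of $G_0$. Evaluating the graded dimension of $F(X)$ on $G_0$ by $\psi$ gives a Laurent polynomial $\chi(X)$ in $z=(z_1,\dots,z_r)$. The map $\chi$ is a ring homomorphism. Hence $\chi(L_\lambda)=s_\lambda(x_1,\dots,x_N)$, where the $x_i$ are the roots of
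$$f(x,z)=\sum_k(-1)^k\chi(\Lambda^kL)\,x^{N-k}.$$

For the trivial grading all $x_i$ equal $1$, so $\dim F(S^nL)=\binom{n+N-1}{n}$. In general, when all $|z_j|=1$, we have $|\chi(S^nL)|\le\dim F(S^nL)$. The series
$$\sum_n\chi(S^nL)t^n=\prod_i(1-x_it)^{-1}$$
then converges for $|t|<1$, so all $|x_i|\le1$.

This applies also to the Galois conjugates of $\psi$. The product of the corresponding polynomials $f$ has integer coefficients and is monic in $x$. By Jensen's formula its Mahler measure is $1$. The theorem of Boyd and Smyth [13] states that an integer Laurent polynomial of Mahler measure $1$ is, up to a sign and a monomial, a product of cyclotomic polynomials evaluated at monomials. Since $\chi(\Lambda^NL)\ne0$, it follows that
$$x_i=\zeta_iz^{m_i},\qquad\zeta_i\text{ roots of unity},\quad m_i\in\mathbb Q^r.\tag{4.3}$$

For (a), take $G_0$ trivial and $r=1$. Setting $z$ and its fractional powers equal to $1$ gives $\zeta_i=1$. Then $\chi(L)=\sum z^{m_i}$ identifies the $m_i$ with the $n_i$.

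For (b), grade $V$ by the generalized eigenspaces of $D$. The eigenvalues generate a subgroup $G_0\times\mathbb Z^r$ of $\mathbb C^\times$. Let $\psi$ be the inclusion, and specialize $z$ to the generators of the free factor. By (4.1), the roots (4.3) become the numbers $q^{N+1-2i}$. No quotient of two of these is a root of unity, so the $m_i$ are distinct.

Thus $\chi(L)$ contains $N$ distinct monomials, and the $\mathbb Z^r$-grading splits $V$ into $N$ lines stable under $D$. A general homomorphism $\mathbb Z^r\to\mathbb Z$ gives the required grading. ∎

## 5. Matrix Coefficients

Fix any regular grading preserved by $P$. Number a homogeneous basis $e_i$ so that the degrees satisfy $n_1<\dots<n_N$. In this section $\lambda,\mu,\nu$ are partitions with at most $N$ parts. A partition is *large* if its $N-1$ successive differences are sufficiently large.

Put $A_\lambda=F(L_\lambda)$. By Lemma 3(a), its lowest degree is $n(\lambda)=\sum\lambda_in_i$, and that component is a line $\mathbb Cv_\lambda$. Let $v_\lambda^*$ be the dual homogeneous functional. Write $A_\lambda^d$ for the component of degree $n(\lambda)+d$, and call $d$ the *depth*. For fixed $d$ and large $\lambda$, the dimension of $A^d_\lambda$ is independent of $\lambda$, since the relevant weight multiplicities are those of a Verma module.

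Let $m:L_\lambda\otimes L_\mu\to L_{\lambda+\mu}$ and $\iota:L_{\lambda+\mu}\to L_\lambda\otimes L_\mu$ be the morphisms that match fixed highest weight vectors. Then $F(m)$ defines a product on $\bigoplus A_\lambda$, and the transpose of $F(\iota)$ defines one on $\bigoplus A_\lambda^*$. Every other summand of $L_\lambda\otimes L_\mu$ has lowest degree greater than $n(\lambda+\mu)$. So $v_\lambda v_\mu$ is a nonzero multiple of $v_{\lambda+\mu}$, and likewise for the duals.

**Lemma 4.** *Left and right multiplication by $v_\mu$ are injective. Hence both are bijections $A^d_\lambda\to A^d_{\lambda+\mu}$ for large $\lambda$. The same holds for $v_\mu^*$.*

**Proof.** For a module $X$ and large $\nu$, taking the coefficient of the highest vector of $L_\nu$ identifies the space of singular vectors of $X\otimes L_\nu$ with $X$. Indeed, this map is injective because $L_\nu$ has only one singular line, and $X\otimes L_\nu$ has $\dim X$ summands.

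Consider
$$g=(1\otimes m)(\iota\otimes1):L_{\lambda+\mu}\otimes L_\nu\to L_\lambda\otimes L_{\mu+\nu}.$$
On singular vectors, $g$ becomes the map $L_{\lambda+\mu}\to L_\lambda$ that applies $\iota$ and takes the coefficient of the highest vector of $L_\mu$. This map preserves highest vectors and commutes with the lowering operators up to nonzero scalars. It is therefore onto, and so $g$ is onto for large $\nu$.

The adjoint of $g$ for the contravariant forms is $g'=(m\otimes1)(1\otimes\iota)$, which is thus injective. By semisimplicity, $F(g')$ and the transpose of $F(g)$ are injective. Up to nonzero scalars, they act by
$$x\otimes v_{\mu+\nu}\mapsto xv_\mu\otimes v_\nu,\qquad\xi\otimes v^*_{\mu+\nu}\mapsto\xi v^*_\mu\otimes v^*_\nu.$$
This proves the claim for right multiplication. Reversing all tensor products proves it for left multiplication. ∎

There are two braidings, $\sigma^+=\sigma$ and $\sigma^-_{X,Y}=\sigma_{Y,X}^{-1}$. We omit the sign in statements that hold for both. For polynomial $X,Y$, and for $x\in F(X)$, $\xi\in F(X)^*$, define an operator on $F(Y)$ by
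$$\pi_Y(\xi,x)y=(1\otimes\xi)F(\sigma_{X,Y})(x\otimes y).$$
It is natural in $X$ and $Y$. If $\xi$ is supported in degree $k$ and $x$ has degree $l$, it raises degrees by $l-k$. The hexagon identities read
$$\pi_Y(\xi,x)\pi_Y(\xi',x')=\pi_Y(\xi\otimes\xi',x\otimes x'),\tag{5.1}$$
$$\pi_{Y\otimes Y'}(\xi,x)=\sum_b\pi_Y(b^*,x)\otimes\pi_{Y'}(\xi,b),\tag{5.2}$$
where $b$ runs through a homogeneous basis of $F(X)$.

Put $t_\mu=\pi_Y(v_\mu^*,v_\mu)$, and define $\kappa$ by
$$F(\sigma)(v_\mu\otimes v_\nu)=\kappa(\mu,\nu)\,v_\nu\otimes v_\mu.$$
By the hexagon identities, $\kappa$ extends to a bicharacter of $\mathbb Z^N$. The eigenvalue of $\sigma^+$ on $L_{2\lambda}$ shows that $\kappa^+$ satisfies (2.2). Also $\kappa^-(\mu,\nu)=\kappa^+(\nu,\mu)^{-1}$. In particular,
$$\kappa(\beta,\beta)\ne1\quad\text{for every }\beta\ne0\text{ in the root lattice}.\tag{5.3}$$

**Lemma 5.** *On $V$ we have $t_\mu e_i=\kappa(\mu,\varepsilon_i)e_i$.*

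**Proof.** The operator $t_\mu$ has degree zero, so it is diagonal on $V$. For strictly decreasing $\nu$, consider the functional $\varphi_\nu=e_i^*\otimes v_\nu^*$ on
$$V\otimes A_\nu=\bigoplus_jA_{\nu+\varepsilon_j}.$$
When (5.2) for $t_\mu$ is composed with $\varphi_\nu$, only $b=v_\mu$ contributes. Thus
$$\varphi_\nu\circ t_\mu=(t_\mu)_{ii}\,\kappa(\mu,\nu)\,\varphi_\nu.$$
On the other hand, $t_\mu$ acts on $v_{\nu+\varepsilon_i}$ by $\kappa(\mu,\nu+\varepsilon_i)$. So it suffices to find $\nu$ with $\varphi_\nu(v_{\nu+\varepsilon_i})\ne0$.

Let $j$ be the largest index such that some $\varphi_\nu$ is nonzero on its $j$-th summand, and fix such a $\nu$. By degrees, $j\le i$. For any $\lambda$, the morphism $1\otimes m$ sends $L_{\nu+\varepsilon_j}\otimes L_\lambda$ into the summands of $L\otimes L_{\nu+\lambda}$ of index at least $j$. Its $j$-th component is a multiple of $m$. By maximality of $j$ there is a constant $C$ such that
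$$C\,\varphi_{\nu+\lambda}(xy)=\varphi_\nu(x)\,v_\lambda^*(y),\qquad x\in A_{\nu+\varepsilon_j},\ y\in A_\lambda.$$

The right side is not identically zero. So $C\ne0$, and $\varphi_{\nu+\lambda}$ is nonzero on $A^d_{\nu+\lambda+\varepsilon_j}$, where $d=n_i-n_j$. If $d>0$, the same formula shows that it vanishes on $v_{\nu+\varepsilon_j}A^d_\lambda$. For large $\lambda$ this contradicts Lemma 4. Hence $j=i$. On the $i$-th summand $\varphi_\nu$ is supported in depth zero, which proves the claim. ∎

From now on $Y=L$, and we drop the subscript. Let $\mathcal A=\mathcal A^\pm\subset\operatorname{End}V$ be the span of all $\pi(\xi,x)$. By (5.1), it is the unital algebra generated by the operators
$$y\mapsto(1\otimes e_i^*)P^{\pm1}(e_j\otimes y).$$
It is therefore independent of the grading. By Lemma 5 and (5.3), the $t_\mu$ generate all diagonal matrices. So $\mathcal A$ is spanned by matrix units.

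**Lemma 6.** *For $d>0$ and large $\lambda$, the part of $\mathcal A$ of degree $d$ is $\pi(v_\lambda^*,A_\lambda^d)$.*

**Proof.** Decomposing $L_\lambda\otimes L_\mu$ in (5.1) gives, for homogeneous arguments,
$$\pi(\xi,x)\pi(\xi',x')=\pi(\xi\xi',xx')+\text{lower terms}.\tag{5.4}$$
In each lower term, the depths of the functional and of the vector are reduced by the same positive amount. There are no lower terms if both functionals, or both vectors, have depth zero.

Put $Z^d_\lambda=\pi(v_\lambda^*,A_\lambda^d)$. For large $\lambda$, Lemma 4 and (5.4) give
$$t_\mu Z^d_\lambda=Z^d_{\lambda+\mu}=Z^d_\lambda t_\mu.$$
By (5.3), conjugation by the $t_\mu$ separates the off-diagonal matrix units. Hence $Z^d_\lambda$ is spanned by matrix units, and so it equals a space $Z^d$ independent of large $\lambda$. For arbitrary $\lambda$ we get $Z^d_\lambda\subset Z^d$. In the same way, for $r>0$ the space $\bar Z^r=\pi((A^r_\lambda)^*,v_\lambda)$ is spanned by matrix units and is independent of large $\lambda$.

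We show by induction on $r$ that $\pi(\xi,x)\in Z^d$ for all $\lambda$, all $\xi\in(A^r_\lambda)^*$ and all $x\in A^{r+d}_\lambda$. The case $r=0$ is done. For $r>0$, the lower terms in (5.4) belong to $Z^d$ by induction, and we calculate modulo $Z^d$.

After multiplication by some $t_\mu$, we may assume that the partition is $2\lambda$ with $\lambda$ large. By Lemma 4 the element then has the form
$$\pi(\xi v_\lambda^*,v_\lambda x)\equiv\pi(\xi,v_\lambda)\pi(v_\lambda^*,x).$$
It remains to show that $BC\in Z^d$ for matrix units $B=\pi(\xi,v_\lambda)\in\bar Z^r$ and $C=\pi(v_\lambda^*,x)\in Z^{r+d}$.

Use Lemma 4 to write $\xi v_\lambda^*=v_\lambda^*\xi'$ and $v_\lambda x=x'v_\lambda$. Then
$$BC\equiv\pi(v_\lambda^*\xi',x'v_\lambda)\equiv\pi(v_\lambda^*,x')\pi(\xi',v_\lambda)=(t_\lambda Ct_\lambda^{-1})(t_\lambda^{-1}Bt_\lambda).$$
The last expression is a multiple of $CB$. If $BC\neq0$, then $B=E_{ik}$ and $C=E_{kj}$, where $i\ne j$ because $d\ne0$. Thus $CB=0$, and $BC\in Z^d$. ∎

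**Theorem 3.** *Let $d$ be the smallest of the gaps $n_{i+1}-n_i$, and let $I$ be the set of indices at which it is attained. Then $E_{i+1,i}\notin\mathcal A^+\cap\mathcal A^-$ for some $i\in I$.*

**Proof.** Suppose not. The operators of degree $d$ on $V$ form the space $U$ with basis $E_{i+1,i}$, $i\in I$. For large $\lambda$ we have $\dim A_\lambda^d=|I|$. By Lemma 6, both maps $x\mapsto\pi^\pm(v_\lambda^*,x)$ are then isomorphisms $A_\lambda^d\to U$.

Define an automorphism $\Theta$ of $A_\lambda^d$ by $v_\lambda x=\Theta(x)v_\lambda$. It does not depend on the braiding. By (5.4), the two isomorphisms carry $\Theta$ to conjugation by $t^+_\lambda$ and by $t^-_\lambda$, respectively. With $\beta=\sum_{i\in I}\alpha_i$, Lemma 5 gives
$$\kappa^+(\lambda,\beta)^{-1}=\det\Theta=\kappa^-(\lambda,\beta)^{-1}=\kappa^+(\beta,\lambda).$$
By (2.2), $a^{(\lambda,\beta)}=1$. This is impossible, since $(\lambda,\beta)>0$. ∎

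## 6. The Standard Limit

Choose a homogeneous basis for the grading of Lemma 3(b). Suppose $h\in\mathbb Z^N$ is nonnegative on the weights of $P$. Then
$$P(\epsilon)=\sum_\mu\epsilon^{(h,\mu)}P_\mu\tag{6.1}$$
is a polynomial in $\epsilon$, conjugate to $P$ for $\epsilon\ne0$. We call $P(0)$ a *limit* of $P$.

A limit is a Hecke symmetry and preserves the same grading. It is of type $gl(N)$, because the dimensions in question are traces of antisymmetrizing idempotents, and hence constant in the family. A limit of a limit is a limit: use $Kh+h'$ with $K$ large.

**Theorem 4.** *After a renumbering of the basis, $P$ has a standard limit $P_p$. In particular, $P$ belongs to an exact, polynomial deformation of multiparameter quantum $gl(N)$.*

**Proof.** Replace $P$ by a limit with the fewest weights. Then any $h$ that is nonnegative on the weights of $P$ vanishes on them.

Let $W$ be a subspace stable under $\mathcal A^\pm$, and put $Q=P^{\pm1}$. It is a coordinate subspace; let $W'$ be its coordinate complement. Stability means
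$$Q(V\otimes W)=W\otimes V.$$
Since $Q$ is a linear combination of $1$ and $Q^{-1}$, we get
$$Q(W\otimes V)\subset W\otimes V+V\otimes W,\qquad Q(W\otimes W)\subset(W\otimes V)\cap(V\otimes W).$$
So $P$ never lowers the number of factors in $W$. By minimality it preserves that number.

It follows that $Q(W'\otimes W)=W\otimes W'$ and $Q(W'\otimes W')=W'\otimes W'$. Thus $Q^{-1}(V\otimes W')=W'\otimes V$, and $W'$ is stable under $\mathcal A^\mp$. Both algebras are spanned by matrix units and contain the diagonal matrices, so they are determined by their stable subspaces. We conclude that
$$E_{ij}\in\mathcal A^+\iff E_{ji}\in\mathcal A^-.\tag{6.2}$$

Put $i$ and $j$ in the same *block* if both $E_{ij}$ and $E_{ji}$ belong to $\mathcal A^+$. By (6.2), they then belong to $\mathcal A^-$ also. Each block is the difference of the index sets of two nested stable subspaces. So $P$ preserves the number of factors in each block, and we may add an arbitrary constant to the degrees in each block.

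Suppose a block has more than one element. Choose these constants very far apart. The new grading is regular, and all its smallest gaps lie within blocks. This contradicts Theorem 3.

Hence all blocks are single indices, and $P$ has weight zero. Number the basis so that each $\operatorname{span}(e_1,\dots,e_k)$ is stable under $\mathcal A^+$. For $i<j$ we then have $P(e_j\otimes e_i)=p_{ji}\,e_i\otimes e_j$ with $p_{ji}\ne0$. The Hecke relation gives
$$P(e_i\otimes e_j)=(a/p_{ji})\,e_j\otimes e_i+(1-a)\,e_i\otimes e_j.$$
Finally, $P$ acts on $e_i\otimes e_i$ by $1$ or $-a$. In the second case $e_i^{\otimes(N+1)}$ would be antisymmetric, which is excluded. So $P$ has the form (2.3). ∎

## 7. The Classification

**Theorem 5.** *Suppose $a$ is not a root of unity. Let $p$ range over the parameters, and $\tau$ over the restrictions of the triple $\tau_p$ defined by (3.1). Then $(p,\tau)\mapsto P(p,\tau)$ is a bijection onto the set of conjugacy classes of Hecke symmetries of type $gl(N)$.*

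**Proof.** The family $P_{s,\tau}(y)$ contains $P_p$, so all its members are of type $gl(N)$, as in Section 6.

Suppose that a symmetry of type $gl(N)$ has weight zero component $P_p$, and that its operator $D$ is diagonal, with entries $D_i$. By (4.2), the number $D_i+(1-a)\sum_{j>i}D_j$ is independent of $i$. Therefore
$$D_i=aD_{i+1}.\tag{7.1}$$

Now let $P$ be any symmetry of type $gl(N)$. By Lemma 3(b) and Theorem 4, there is a basis in which $D$ is diagonal, the weight zero component of $P$ is some $P_p$, and some $h$ is positive on all other weights. Since $P$ commutes with $D\otimes D$, equation (7.1) shows that all its weights have height zero. By Theorem 2, $P$ belongs to a class $P(p,\tau)$.

To prove injectivity, note that $P_{s,\tau}$ is fixed under conjugation by $\operatorname{diag}(z,z^2,\dots,z^N)$. Its operator $D$ commutes with these matrices, so it is diagonal and satisfies (7.1).

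Suppose $g$ conjugates $P_{s,\tau}$ to $P_{s',\tau'}$. Then $g$ conjugates $D$ to $D'$. Their entries are geometric progressions with the same ratio and the same set of terms. As $a$ is not a root of unity, $D=D'$ and $g$ is diagonal. The weight zero components therefore agree, so $p_s=p_{s'}$. Finally, $\tau$ consists of those arrows of $\tau_p$ for which $\mu_\alpha$ is a weight. Hence $\tau=\tau'$. ∎

**Corollary.** *For each $N$ there is a finite set $S_N$ of roots of unity such that, for $a\notin S_N$, every Hecke symmetry of type $gl(N)$ is conjugate to a matrix (2.5).*

**Proof.** The pairs $(a,P)$ with $a\neq0$ and $P$ of type $gl(N)$ form a constructible set, since only the degrees $k\le N+1$ need to be tested. By Chevalley's theorem, so do the pairs for which $P$ is conjugate to a matrix satisfying the hypotheses of Theorem 2. Here we use that there are only finitely many possible sets of weights.

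The difference of these two sets projects to a constructible subset of the $a$-line. By Theorem 5 this subset consists of roots of unity, so it is finite. Adjoin the square and cube roots of $1$, and apply Theorem 2. ∎

This argument does not determine $S_N$.

## 8. Formal and Exact Deformations

We now allow any $a\neq 0$ with $a^2\ne1$ and $a^3\ne1$. A *formal deformation* of $P_p$ is a solution $P(\epsilon)$ of (2.1) over $\mathbb C[[\epsilon]]$, with $a$ fixed and $P(0)=P_p$. It is *exact* if it has a positive radius of convergence.

We use the first order classification of Frønsdal and Galindo [2, Theorem 4 and Sections 4–7], in the following form. For these values of $a$, every solution of (3.2–3) is the sum of a change of basis $[A\otimes1+1\otimes A,P_p]$, a variation of $p$, and elementary deformations of nonzero weight and height zero. By Lemma 2, the elementary deformations have the weights $\mu_\alpha$ of $\tau_p$.

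**Theorem 6.** *(a) Up to a formal change of basis, the formal deformations of $P_p$ are exactly the series*
$$P_{s(\epsilon),\tau}(y(\epsilon)),$$
*where $\tau$ is a restriction of $\tau_p$, $s(\epsilon)$ is a formal solution of (2.4) with $p_{s(0)}=p$, and $y(0)=0$.*

*(b) A first order deformation extends to a formal one if and only if its variation of $p$ preserves (3.1), to first order, for every arrow whose elementary deformation occurs in it. It then extends to an exact deformation.*

**Proof.** The series in (a) are deformations by Theorem 1. Conversely, let $P(\epsilon)$ be a formal deformation, and put $M=M_{\tau_p}$. Suppose inductively that
$$P(\epsilon)\equiv P_{p(\epsilon)}+U(\epsilon)+\epsilon^n\delta\pmod{\epsilon^{n+1}},$$
where $p(\epsilon)$ is a parameter with $p(0)=p$, $U(0)=0$, all weights of $U$ lie in $M$, and no weight of $\delta$ lies in $M$.

The set $M$ is closed under addition. So the error terms of $P_{p(\epsilon)}+U(\epsilon)$ in (2.1) have all their weights in $M$. The components outside $M$ then show that $\delta$ solves (3.2–3).

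Changes of basis and variations of $p$ have weights that are roots or zero, and these are not in $M$. Hence $\delta$ has no elementary part. We remove it by a change of basis and a change of $p(\epsilon)$, both of order $\epsilon^n$. In the limit, $P(\epsilon)=P_{p(\epsilon)}+U(\epsilon)$.

Some $h$ is positive on $M$, and every arrow of $p(\epsilon)$ is an arrow of $p$. Let $\tau$ consist of those arrows of $p(\epsilon)$ for which $c_\alpha(P(\epsilon))\ne0$. Choose $s(0)$ by Lemma 1, and set
$$s(\epsilon)=s(0)+\frac1{2\hbar}\log\frac{p(\epsilon)}p,\qquad y_\alpha(\epsilon)=\frac{c_\alpha(P(\epsilon))}{c_\alpha(P_{s(\epsilon),\tau})}.$$
Then $s(\epsilon)$ solves (2.4). The denominators are nonzero at $\epsilon=0$, so $y_\alpha\in\epsilon\,\mathbb C[[\epsilon]]$. Lemma 2 and the minimal weight argument of Theorem 2 are valid over the field $\mathbb C((\epsilon))$. They give $P(\epsilon)=P_{s(\epsilon),\tau}(y(\epsilon))$, which proves (a).

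Necessity in (b) follows by taking the first order term in (a). For sufficiency, let $\tau$ consist of the arrows that occur. The hypothesis says that the variation of $p$ comes from a solution of (2.4) of the form $s(0)+\epsilon\dot s$. Taking $y$ linear in $\epsilon$, and applying a change of basis $e^{\epsilon A}$, gives an exact deformation with the prescribed first order term. ∎

The condition $a^3\ne1$ cannot be dropped from Theorem 6. The exceptional series of [2] consists of essential exact deformations of nonzero height, which are not of the form in (a).
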